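\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\STAB}{STAB}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{An Erd\H{o}s--Hajnal Theorem for Graphs\\ with Small Semidefinite Formulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
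\maketitle

\begin{abstract}
We prove that if the stable set polytope of an $n$-vertex graph has a semidefinite extended formulation of size $s$, then the graph contains a clique or a stable set of size $2^{c(\log^2 n/\log s)^{1/7}}$, where $c>0$ is an absolute constant. Thus a formulation of polynomial size forces a clique or stable set of size $2^{\Omega(\log^{1/7}n)}$, and \emph{every} graph whose cliques and stable sets have size $2^{(\log n)^{o(1)}}$ needs formulations of size $n^{(\log n)^{1-o(1)}}$. The theorem extends to approximate relaxations. Lexicographic powers show that its form is correct: up to a factor of $\log\log n$, the exponent $1/7$ cannot be raised above $1/2$. The proof shows that a small formulation lets us halve the edge density of any large induced subgraph while losing a controlled fraction of its vertices.
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

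The \emph{stable set polytope} $\STAB(G)$ of a graph $G$ is the convex hull of the indicator vectors of its stable sets. Since the work of Yannakakis~\cite{Yan91}, a basic question in combinatorial optimization has been which graphs allow this polytope to be written as the projection of a small linear or semidefinite program. The best known positive example is that of perfect graphs, for which a semidefinite program of size $n+1$ suffices~\cite{GLS86}.

Perfect graphs are also a standard example in Ramsey theory. Write $\hom(G)=\max\{\alpha(G),\omega(G)\}$ for the size of the largest clique or stable set. Every $n$-vertex graph has $\hom(G)\ge\frac12\log n$~\cite{ES35}, and a random graph has $\hom(G)\le 2\log n$~\cite{Erd47}, whereas a perfect graph has $\hom(G)\ge\sqrt n$. Erd\H{o}s and Hajnal~\cite{EH89} showed that excluding any one induced subgraph already forces $\hom(G)\ge 2^{\Omega(\sqrt{\log n})}$. It is natural to ask whether the two properties of perfect graphs are related. \emph{Does a small formulation of $\STAB(G)$, with no other assumption on $G$, force a large clique or stable set?}

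The known lower bounds on formulation size do not address this question. Fiorini et al.~\cite{FMPTW15} constructed graphs that need linear programs of size $2^{\Omega(\sqrt n)}$, and G\"o\"os, Jain and Watson~\cite{GJW18} raised this to $2^{\Omega(n/\log n)}$. Lee, Raghavendra and Steurer~\cite{LRS15} proved the first superpolynomial bounds for semidefinite programs, and exponential or nearly exponential bounds have recently been obtained for constraint satisfaction problems~\cite{KL26,BI26} and for matchings~\cite{OAI26}. All of these concern particular structured instances. The closest earlier result is due to Braun, Fiorini and Pokutta~\cite{BFP16}, who proved superpolynomial bounds for linear formulations of the random graph $G(n,p)$ when $(\log n)^{6+\eps}/n\le p=o(1/\log n)$. Their range stops short of constant $p$, where cliques and stable sets are both logarithmic. We know of no published superpolynomial bound even for $G(n,1/2)$.

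We give a positive answer, in a form that allows approximation. A \emph{relaxation of size $s$} for $G=(V,E)$ is a set $\cK\supseteq\STAB(G)$ that is an affine image of an affine slice of the cone of $s\times s$ positive semidefinite (PSD) matrices. For $R\subseteq V$ let $\val(R)=\sup_{x\in\cK}\sum_{v\in R}x_v$. The relaxation has \emph{gap $\Gamma\ge1$} if $\val(R)\le\Gamma\,\alpha(G[R])$ for every $R$. It is an \emph{extended formulation} if $\cK=\STAB(G)$.

\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ such that if a graph $G$ on $n\ge2$ vertices has a relaxation of size $s$ and gap $\Gamma$, then
\[
\log n\;\le\; C\,\Gamma^2\,\sqrt{\log(ns)}\;\bigl(\log\hom(G)\bigr)^{7/2}.
\]
\end{theorem}

An extended formulation has gap $1$, and it has $s^2\ge n$ because $\STAB(G)$ has dimension $n$. So it forces
\[
\log\hom(G)\ge c\,\bigl(\log^2n/\log s\bigr)^{1/7}.
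\]
The ratio $\log^2 n/\log s$ is the right parameter, as the following simple construction shows.

\begin{theorem}\label{thm:construction}
For all large $n$ and all $s$ with $n^2\le s\le n^{\log n}$, there is an $n$-vertex graph $G$ with a linear extended formulation of size at most $s$ and
\[
\log\hom(G)\le O\bigl((\log^2n/\log s)^{1/2}\log\log n\bigr).
\]
\end{theorem}

Together the theorems locate the size at which formulations stop forcing large cliques or stable sets: it is $n^{(\log n)^{1-o(1)}}$. They do not determine the best exponent, which lies between $1/7$ and $1/2$. Reading Theorem~\ref{thm:main} in the two directions gives the following.

\begin{corollary}\label{cor:main}
Let $G$ be a graph on $n$ vertices.
\begin{enumerate}
\item If $G$ has a relaxation of polynomial size and constant gap, then $\hom(G)\ge2^{\Omega(\log^{1/7}n)}$.
\item If $\hom(G)\le2^{(\log n)^{o(1)}}$, then every relaxation with gap $(\log n)^{o(1)}$ has size at least $n^{(\log n)^{1-o(1)}}$.
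\end{enumerate}
\end{corollary}

The second part applies with high probability to $G(n,p)$ whenever $\min\{p,1-p\}\ge2^{-(\log n)^{o(1)}}$, which includes all constant $p$. It also applies to the explicit Ramsey graphs of~\cite{BRSW12,CZ19,Li23}, without using anything about how they are built. When $\hom(G)\le(\log n)^{1+o(1)}$ it matches the formulation that lists all stable sets.

\begin{quote}
\begin{remark}[\emph{The different models of formulations}]
We work in the \emph{non-uniform} model of~\cite{BFP16}, where the program may depend arbitrarily on $G$ and only the objective changes with $R$. This is more permissive than the \emph{uniform} model, where one program must serve all graphs. Linear programs with $s$ nonnegative variables are the special case of diagonal matrices. Since $\hom$ is invariant under complementation, our results hold for clique polytopes as well.
\end{remark}
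\end{quote}

\section{Stable Sets in Random Induced Subgraphs}

We first explain why the question is not settled by existing arguments, and what we use instead.

\subsection{Forbidden Subgraphs and Clique Inequalities}

Graphs with no large clique or stable set are known to resemble random graphs in several ways. Their edge density is bounded away from $0$ and $1$~\cite{ES72}, they contain all small graphs as induced subgraphs~\cite{PR99}, and resolution has no short proof of their Ramsey property~\cite{LPRT17}. One might therefore look inside $G$ for a fixed hard induced subgraph, which is the method of~\cite{BFP16}. But a graph on $m$ vertices has a formulation of size $2^m$. A bound of $s$ on the size therefore excludes no subgraph on fewer than $\log s$ vertices, and the Erd\H{o}s--Hajnal theorem says nothing about excluded graphs on $\log n$ vertices.

Another standard route goes through the clique inequalities and the problem of separating cliques from stable sets~\cite{Yan91}. This also fails here, since random graphs have separators of polynomial size~\cite{BLT14}.

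\subsection{From Planted Stable Sets to Size Lower Bounds}

We use instead the inequalities $\sum_{v\in R}x_v\le\alpha(G[R])$ for large random sets $R$. The graph $G$ is fixed, and all the randomness is in the choice of vertices. Suppose that $R$ almost never contains a stable set of size $k$, although $G$ contains many. We can then \emph{plant} one, by adding to $R$ a random stable set $S$ of size $k$. If no subset of at most $j$ vertices is too likely to lie in $S$, then the planting is nearly invisible to polynomials of degree $j$ in the indicator vector of $R$. (This is a local form of the spread condition of~\cite{FKNP21}.)

We turn this into a lower bound by \emph{pseudo-calibration}, a technique of Barak, Hopkins, Kelner, Kothari, Moitra and Potechin~\cite{BHKKMP19} that Brown-Cohen and Raghavendra~\cite{BR20} applied to linear formulations. We truncate the likelihood ratio of the planted distribution at degree $j$, and pair it with the slacks of the relaxation. The pairing is negative, because it behaves as if $R$ contained $S$. If the relaxation is small, the pairing is also almost nonnegative, which is a contradiction.

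\section{A Technical Overview}

This section is informal, and nothing in the proofs depends on it. Write $h=\hom(G)$.

\subsection{Warm Up}

Suppose that every large subset of $V$ has edge density between $0.1$ and $0.9$, and let $k$ be a small multiple of $\log n$. Then $k$ random vertices form a stable set with probability $2^{-\Theta(k^2)}$, so a sample $R$ of $2^{\delta k}$ vertices contains none, for small $\delta>0$.

The difficulty is to find a planted distribution. A uniformly random stable set need not work, since its vertices may cluster in a way that is visible from just a few of them. We therefore choose sets $U_1,\dots,U_k$ that maximize the probability that a random transversal is stable, with a mild penalty for using small sets. If a few vertices of a random stable transversal were strongly correlated, then restricting their sets to the common non-neighborhood of a second transversal would improve this choice. So at the maximum they are not. This argument combines dependent random choice~\cite{FS11} with Zykov's device of cloning a vertex.

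\subsection{The Main Analysis}

In general the density of a large subset can be as low as $1/h$, and the bound of the warm up degrades polynomially with the density. That would give only $h\ge(\log n)^{1+c}$. We proceed instead by iterative sparsification, in the spirit of~\cite{NSS23}.

Suppose we have reached a subset with all relative degrees at most $\eps$, and that none of its large subsets is much sparser. We then plant stable sets of size $k\approx t/\eps$, where $t$ is about $\sqrt{\log s}$. The greedy algorithm need not find such sets, because the non-neighborhood of its first $1/\eps$ choices may be dense. A counting version of the exchange argument of Erd\H{o}s and Szemer\'edi~\cite{ES72} shows that they are nevertheless plentiful, at a cost of $O(t\log h)$ bits per vertex for every $\eps\ge1/h$. The warm up argument then applies, and contradicts the existence of a small relaxation. So the density can always be halved at a cost of $\sqrt{\log s}\cdot\mathrm{polylog}(h)$ bits. After about $\log h$ halvings we would have a stable set larger than $h$, so the vertices must run out first.

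It remains to show that the pairing is almost nonnegative. As in~\cite{LRS15}, we start from a PSD factorization of the slacks. As in Kothari and Lin~\cite{KL26}, we write a smoothed factor as a square, and charge the error to the high-degree part of its square root. We need such a square root for very biased bits. We build it one coordinate at a time, and control it by a Schatten norm with exponent just above $1$.

\section{Preliminaries}

\subsection{General Notation}
\begin{itemize}
\item Logarithms are to base $2$. A set of size $m\ge1$ has at most $(2m)^j$ subsets of size at most $j$.
\item For $\rho\in\mathbb R^V$ and $A\subseteq V$ we write $\rho^A=\prod_{v\in A}\rho_v$.
\item A \emph{distribution} is a probability distribution on $V$. Its largest atom is $\|\pi\|_\infty$. Inequalities between distributions are pointwise.
\item $N[v]$ consists of $v$ and its neighbors. A tuple $x$ of vertices is \emph{stable} if its entries are distinct and pairwise non-adjacent. We write $W(x)=V\setminus\bigcup_iN[x_i]$.
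\item $Z_k(\pi)$ is the probability that $k$ independent samples from $\pi$ form a stable tuple.
\item The \emph{density} of $\pi$ is $d(\pi)=\sum_v\pi(v)\,\pi(N[v])$. We call $\pi$ \emph{$\eps$-sparse} if $\pi(N[v])\le\eps$ for all $v$ in its support.
\end{itemize}

\subsection{Graphs}

\begin{fact}\label{fact:greedy}
If some distribution is $\eps$-sparse, then $\alpha(G)\ge1/\eps$.
\end{fact}
\begin{proof}
The sets $N[v]$, for $v$ in a maximal stable subset of the support, cover the support.
\end{proof}

\begin{fact}\label{fact:ramsey}
Let $b,r\ge1$ be integers with $\omega(G)<2^b$. If $\|\pi\|_\infty\le2^{-2br}$, then $Z_r(\pi)\ge2^{-br^2}$.
\end{fact}
\begin{proof}
By the Erd\H{o}s--Szekeres bound~\cite{ES35}, any $\binom{\omega(G)+r-1}{r-1}$ vertices contain a stable set of size $r$. This number is at most $m=2^{b(r-1)}$. With probability at least $1/2$, $m$ samples from $\pi$ are distinct. Hence $m^rZ_r(\pi)\ge1/2$.
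\end{proof}

The next lemma is a weighted form of the method of Kleitman and Winston~\cite{KW82}. We prove it in Appendix~\ref{app:kw}.

\begin{lemma}\label{lem:kw}
Let $k\ge2$ and $0<a\le1$. Suppose that $d(\pi(\cdot\mid X))\ge a$ whenever $\pi(X)>e^{-ak/2}$. Then $Z_k(\pi)\le2^ke^{-ak^2/5}$.
\end{lemma}

\subsection{Semidefinite Relaxations}

We use the factorization theorem for semidefinite programs~\cite{FMPTW15,GPT13}, together with a rescaling of the kind introduced in~\cite{BDP15}. A proof is included in Appendix~\ref{app:fact}.

\begin{fact}\label{fact:factor}
Fix a relaxation of size $s$ and a function $f$ with $\val(R)\le f(R)\le n^2$ for all $R\subseteq V$. There are PSD matrices $P(R)$, for $R\subseteq V$, and $Q(S)$, for stable sets $S$, all of the same order at most $s+1$, such that
\[
\tr\bigl(P(R)Q(S)\bigr)=f(R)-|R\cap S|,\qquad \tr P(R)\le n^2,\qquad \tr Q(S)\le s+1.
\]
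\end{fact}

\section{Sparsification}\label{sec:sparsify}

Fix $G$ and a relaxation of size $s$ and gap $\Gamma$. By adjusting $C$ we may assume that $\Gamma$ is an integer, that $n$ is large, and that $\Gamma^2\sqrt{\log(ns)}\le\log n$.

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\textbf{Important Parameters.} Throughout Sections~\ref{sec:sparsify} and~\ref{sec:planted} we use
\begin{gather*}
h=\hom(G),\qquad b=\lceil\log 2h\rceil,\qquad \sigma=\log(ns),\qquad j=2\bigl\lceil\sqrt{\sigma/b}\,\bigr\rceil,\qquad \ell=bj,\\
t=2^{15}\Gamma\ell,\qquad g=26bt,\qquad \eta=\ell/g,\qquad L=2g/\eta .
\end{gather*}
Here $j$ is the truncation degree, $t/\eps$ is the scale of the planted set at density $\eps$, and $L$ is the number of bits we pay to halve the density.
\end{minipage}}
\end{center}

We record some consequences. Since $\log n\le2h$, both $h$ and $b$ are large. Since $b\le2\sigma$, we have $\ell\le5\sqrt{\sigma b}$, and so $t=O(h\sqrt b)$ and $L=O(\Gamma^2b^{5/2}\sqrt\sigma)$. It follows that
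\begin{equation}\label{eq:params}
\ell j\ge4\sigma,\qquad 2th\le2^{3b},\qquad 2e\Gamma\le2^\ell,\qquad 16\log(2n)\le2^{4b},\qquad L\ge2g.
\end{equation}
Also $\val(R)\le\Gamma n\le n^2$ for every $R$.

\subsection{The Two Main Lemmas}

The first lemma supplies the planted distribution. It is purely combinatorial and is proved in Section~\ref{sec:planted}.

\begin{lemma}\label{lem:planted}
Let $\eps\le1$, and let $\pi_0$ be $\eps$-sparse with $\|\pi_0\|_\infty\le2^{-2L}$. There are an integer $k$ with $t/(8\eps)\le k\le t/(2\eps)$, a distribution $\pi\le2^{L/2}\pi_0$, and a random stable set $S$ of size $k$ such that
\[
\Pr[A\subseteq S]\le2^{5\ell j}\,(k\pi)^A\qquad\text{whenever }|A|\le j.
\]
\end{lemma}

The second lemma says that a small relaxation cannot tell that such a set is absent from a random sample. It is proved in Section~\ref{sec:positivity}.

\begin{lemma}\label{lem:size}
Fix a relaxation of size $s$ with $\val\le n^2$, and let $j\ge2$ be even. Let $\pi$ be a distribution and $S$ a random stable set of size $k\ge1$ with $\Pr[A\subseteq S]\le\Xi\,(k\pi)^A$ for all $|A|\le j$. Let $\lambda\ge\max\{k,16\log(2n)\}$ be such that $\rho=\lambda k\pi$ has entries at most $1$, and let $R$ contain each vertex $v$ independently with probability $\rho_v$. If
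\[
\Pr[\val(R)>k-1]\le\frac1{12n^4\,\Xi},
\]
then
\[
\Bigl(\frac{\lambda}{16\log(2n)}\Bigr)^{j/4}\le4(s+1)^2n^2\,\Xi\,(4k)^j.
\]
\end{lemma}

\subsection{Halving the Density}

\begin{lemma}\label{lem:halve}
Let $\eps\le1$, and let $\pi_0$ be $\eps$-sparse with $\|\pi_0\|_\infty\le2^{-2L}$. Then there is an $(\eps/2)$-sparse distribution $\pi'\le2^{L+1}\pi_0$.
\end{lemma}

\begin{proof}
It is enough to find $\mu\le2^L\pi_0$ with $d(\mu)<a:=\eps/8$. Indeed, the set $X=\{v:\mu(N[v])\le\eps/4\}$ then has $\mu(X)\ge1/2$, and we can take $\pi'=\mu(\cdot\mid X)$. So suppose that
\begin{equation}\label{eq:dense}
d(\mu)\ge a\qquad\text{for every distribution }\mu\le2^L\pi_0 .
\end{equation}

Take $k$, $\pi$ and $S$ from Lemma~\ref{lem:planted}. We will apply Lemma~\ref{lem:size} with $\Xi=2^{5\ell j}$ and $\lambda=2^{40\ell}$. Fact~\ref{fact:greedy} gives $\eps\ge1/h$, so $4k\le2th\le2^{3b}$. By~\eqref{eq:params}, $\lambda\ge\max\{k,16\log(2n)\}$. The entries of $\rho=\lambda k\pi$ are at most $2^{40\ell+3b-3L/2}\le1$.

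Let $k'=\lceil k/\Gamma\rceil$. Then $k'\ge j$ and $2^9\ell\le ak'\le t/16$. If $\pi(X)>e^{-ak'/2}$, then $\pi(X)\ge2^{-L/2}$, and so $\pi(\cdot\mid X)\le2^L\pi_0$. By~\eqref{eq:dense} and Lemma~\ref{lem:kw},
\[
Z_{k'}(\pi)\le\bigl(2\cdot2^{-100\ell}\bigr)^{k'}.
\]
If $\alpha(G[R])<k'$, then $\val(R)\le\Gamma(k'-1)\le k-1$. A union bound over stable sets of size $k'$ therefore gives
\[
\Pr[\val(R)>k-1]\le\frac{(\lambda k)^{k'}}{k'!}\,Z_{k'}(\pi)\le\bigl(2e\Gamma\lambda\,2^{-100\ell}\bigr)^{k'}\le2^{-59\ell j}.
\]
Since $12n^4\,\Xi\le2^{7\ell j}$, Lemma~\ref{lem:size} applies. Taking logarithms in its conclusion and using~\eqref{eq:params},
\[
10\ell j-\ell\le(4+2\sigma)+5\ell j+3\ell .
\]
As $j\ge2$, this gives $3\ell j\le4+2\sigma$, which contradicts $\ell j\ge4\sigma$.
\end{proof}

\subsection{Proof of Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\log n\ge(b+1)(L+1)$. The uniform distribution on $V$ is $1$-sparse. Suppose that for some $i<b$ we have a $2^{-i}$-sparse distribution with atoms at most $2^{i(L+1)}/n$. These atoms are at most $2^{-2L}$, so Lemma~\ref{lem:halve} gives the same statement for $i+1$. We thus reach a $2^{-b}$-sparse distribution, and Fact~\ref{fact:greedy} gives $\alpha(G)\ge2^b>h$. This is impossible. Hence
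\[
\log n<(b+1)(L+1)=O\bigl(\Gamma^2b^{7/2}\sqrt\sigma\bigr).\qedhere
\]
\end{proof}

\section{The Planted Distribution}\label{sec:planted}

Here we prove Lemma~\ref{lem:planted}. Fix $\eps$ and $\pi_0$ as in its statement, and let $K=\lfloor t/(2\eps)\rfloor$. Then $K\ge t/(4\eps)$. By Fact~\ref{fact:greedy} and~\eqref{eq:params}, $2K\le2^{3b}$.

\subsection{Counting Stable Sets by Exchanges}

The following argument removes $t$ vertices from a stable set and adds $2t$ new ones, as in~\cite{ES72}.

\begin{lemma}\label{lem:exchange}
For every $1\le k\le K$ we have $Z_k(\pi_0)\ge2^{-13btk}$.
\end{lemma}

\begin{proof}
Note that $\|\pi_0\|_\infty\le2^{-7bt}$. For $k\le2t$ the claim follows from Fact~\ref{fact:ramsey}. For $k>2t$ it is enough to show that $Z_k(\pi_0)\ge2^{-13bt^2}Z_{k-t}(\pi_0)$.

Call a stable tuple $y$ \emph{open} if $\pi_0(W(y))\ge2^{-3bt}$. Let $q$ be the probability that $k-2t$ samples from $\pi_0$ form an open stable tuple.

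Let $x$ be a stable $(k-t)$-tuple in the support of $\pi_0$. For $v\sim\pi_0$, the number of indices $i$ with $v\in N[x_i]$ has mean at most $\eps k\le t/2$. So it is at most $t$ with probability at least $1/2$. There are at most $k^t$ sets of $t$ indices, and $1/(2k^t)\ge2^{-3bt}$. Hence deleting some $t$ entries of $x$ leaves an open tuple. By a union bound over the deleted indices,
\[
Z_{k-t}(\pi_0)\le k^tq\le2^{3bt}q.
\]

If $y$ is open, then $\pi_0(\cdot\mid W(y))$ has atoms at most $2^{-4bt}$. By Fact~\ref{fact:ramsey}, $2t$ further samples all lie in $W(y)$ and form a stable tuple with probability at least $2^{-6bt^2}\cdot2^{-4bt^2}$. Thus $Z_k(\pi_0)\ge2^{-10bt^2}q$, and the claim follows.
\end{proof}

\subsection{An Extremal Configuration}

A \emph{configuration} is a sequence $\bU=(U_1,\dots,U_k)$ of sets of positive $\pi_0$-measure, with $0\le k\le K$. The sets may overlap or coincide. Let $Z(\bU)$ be the probability that independent samples from the distributions $\pi_0(\cdot\mid U_i)$ form a stable tuple. The \emph{score} of $\bU$ is
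\[
Z(\bU)\prod_{i=1}^k\beta(U_i),\qquad\text{where }\ \beta(U)=2^g\,\pi_0(U)^\eta .
\]
Fix a configuration $\bU$ of maximum score. Write $Z=Z(\bU)$, $\pi_i=\pi_0(\cdot\mid U_i)$ and $\beta_i=\beta(U_i)$.

By Lemma~\ref{lem:exchange}, the configuration consisting of $K$ copies of $V$ has score at least $2^{gK/2}$. The score of $\bU$ is at most $2^{gk}$. Therefore $Z>0$ and
\begin{equation}\label{eq:k}
t/(8\eps)\le K/2\le k\le t/(2\eps).
\end{equation}

Let $J\subseteq[k]$ have size $r\ge1$, let $I=[k]\setminus J$, and write $\beta_J=\prod_{i\in J}\beta_i\le2^{gr}$. We compare $\bU$ with three other configurations. In the first we delete the sets indexed by $J$. In the second we replace each of them by a copy of $U_i$, for one $i\in J$. In the third we intersect each of them with a set $W$, where $\pi_i(W)>0$ for all $i\in J$. Maximality gives
\begin{align}
Z(\bU_I)&\le\beta_J\,Z,\label{eq:delete}\\
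\beta_i^r\,Z(\bU_I,U_i,\dots,U_i)&\le\beta_J\,Z,\label{eq:clone}\\
Z\bigl(\bU_I,(U_i\cap W)_{i\in J}\bigr)&\le Z\prod_{i\in J}\pi_i(W)^{-\eta}.\label{eq:restrict}
\end{align}
Since $Z(\bU_I)\ge Z$, the case $J=\{i\}$ of~\eqref{eq:delete} gives $\beta_i\ge1$. That is, $\pi_0(U_i)\ge2^{-g/\eta}$, and so
\begin{equation}\label{eq:depth}
\pi_i\le2^{L/2}\pi_0\qquad\text{for every }i.
\end{equation}

\subsection{Small Marginals Are Nearly Independent}

Let $\nu$ be the law of $(v_1,\dots,v_k)\sim\pi_1\times\dots\times\pi_k$ conditioned on being stable. Write $\nu_J$ for its marginal on the coordinates in $J$, and $\pi_J=\prod_{i\in J}\pi_i$ for the corresponding product distribution.

\begin{lemma}\label{lem:chi}
For every $J$ with $1\le|J|\le j$,
\[
\chi_J:=\sum_u\frac{\nu_J(u)^2}{\pi_J(u)}\le2^{2\ell j+1}.
\]
\end{lemma}

\begin{proof}
Let $r=|J|$. Take $x,x'\sim\pi_I$ and $u\sim\pi_J$ independently, and write $\one_x$ for the indicator that $x$ is stable. For each fixed $u$ we have $\nu_J(u)/\pi_J(u)=\Pr_x[(x,u)\text{ is stable}]/Z$. Hence
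\[
Z^2\chi_J=\Pr\bigl[(x,u)\text{ and }(x',u)\text{ are both stable}\bigr].
\]
If $(x',u)$ is stable, then $x'$ is stable and all entries of $u$ lie in $W(x')$. We condition on $x'$, apply~\eqref{eq:restrict} with $W=W(x')$, and then use H\"older's inequality:
\begin{equation}\label{eq:holder}
Z^2\chi_J\le Z\,\E\Bigl[\one_{x'}\prod_{i\in J}\pi_i(W(x'))^{1-\eta}\Bigr]\le Z\cdot Z(\bU_I)^\eta\,M^{1-\eta},
\end{equation}
where $M=\E\bigl[\one_x\prod_{i\in J}\pi_i(W(x))\bigr]$. (If some $\pi_i(W(x'))$ vanishes, then that $x'$ contributes nothing.)

We now bound $M$. By the inequality of arithmetic and geometric means,
\[
\beta_JM\le\frac1r\sum_{i\in J}\beta_i^r\,\E\bigl[\one_x\,\pi_i(W(x))^r\bigr].
\]
Fix $i\in J$, and split the expectation into two parts.

The tuples $x$ with $\pi_i(W(x))<2^{-g}$ contribute at most $\beta_i^r2^{-gr}Z(\bU_I)$ to the $i$-th summand. This is at most $\beta_JZ$, by~\eqref{eq:delete} and $\beta_i\le2^g$.

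For the other tuples, \eqref{eq:depth} shows that $\pi_i(\cdot\mid W(x))$ has atoms at most $2^{g-3L/2}\le2^{-2br}$. By Fact~\ref{fact:ramsey}, $r$ samples from $\pi_i$ extend a stable $x$ to a stable tuple with probability at least $2^{-br^2}\pi_i(W(x))^r$. So these tuples contribute at most $2^{br^2}\beta_i^rZ(\bU_I,U_i,\dots,U_i)$. By~\eqref{eq:clone}, this is at most $2^{br^2}\beta_JZ$.

Thus $M\le2^{br^2+1}Z$. Also $Z(\bU_I)\le2^{gr}Z$ by~\eqref{eq:delete}. Substituting into~\eqref{eq:holder} gives $\chi_J\le2^{\eta gr+br^2+1}$. Finally, $\eta g=\ell$ and $br^2\le\ell j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:planted}]
Let $\pi=\frac1k\sum_i\pi_i$. The bounds on $k$ and $\pi$ are~\eqref{eq:k} and~\eqref{eq:depth}.

Put $\Xi_0=2^{2\ell j+3\ell+2}$. Call a tuple $v$ \emph{typical} if $\nu_J(v_J)\le\Xi_0\,\pi_J(v_J)$ for all $J$ with $1\le|J|\le j$. Under $\nu$, the ratio $\nu_J(v_J)/\pi_J(v_J)$ has mean $\chi_J$. There are at most $(2k)^j\le2^{3\ell}$ sets $J$. So by Lemma~\ref{lem:chi} and Markov's inequality, $v\sim\nu$ is typical with probability at least $1/2$.

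Let $S$ be the set of entries of $v\sim\nu$ conditioned on being typical. Each marginal of this conditioned law on at most $j$ coordinates is at most $2\Xi_0\pi_J$. For $|A|\le j$, summing over the positions that the elements of $A$ can occupy gives
\[
\Pr[A\subseteq S]\le2\Xi_0\prod_{a\in A}\sum_{i=1}^k\pi_i(a)=2\Xi_0\,(k\pi)^A .
\]
Since $2\Xi_0\le2^{5\ell j}$, the lemma follows.
\end{proof}

\section{Approximate Positivity}\label{sec:positivity}

Here we prove Lemma~\ref{lem:size}. This section does not use the parameter choices of Section~\ref{sec:sparsify}. For $0<\theta\le1$ we write $p=1+\theta$.

\subsection{A Square Root for One Coordinate}

\begin{lemma}\label{lem:onestep}
Let $Y_0,Y$ be PSD matrices and $0<\rho\le1$. Put
\[
X=(1-\rho)Y_0+\rho Y,\qquad \Delta=Y^{1/2}-X^{1/2},\qquad \gamma=\theta\rho/16.
\]
Then
\[
\tr(X+\gamma\Delta^2)^p\le(1-\rho)\tr Y_0^p+\rho\tr Y^p .
\]
\end{lemma}

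\begin{proof}
For PSD matrices $A,D$ define $\cB(A,D)=\tr A^p-\tr D^p-p\tr\bigl(D^\theta(A-D)\bigr)$. We first show that
\begin{equation}\label{eq:klein}
\cB(A,D)\ge\theta\tr\bigl(D^\theta(A^{1/2}-D^{1/2})^2\bigr)\ge0 .
\end{equation}
For a scalar $y>0$, the inequalities $y^\theta\ge1+\theta\ln y$ and $\ln y\ge2-2/\sqrt y$ give
\[
y^p-1-p(y-1)\ge\theta(y\ln y-y+1)\ge\theta(\sqrt y-1)^2 .
\]
By homogeneity and continuity, \eqref{eq:klein} holds for all nonnegative scalars. For matrices we argue as in Klein's inequality. Let $(a_i,e_i)$ and $(d_l,e'_l)$ be orthonormal eigensystems of $A$ and $D$. Each side of the first inequality in~\eqref{eq:klein} is the sum over $i,l$ of $\langle e_i,e'_l\rangle^2$ times the same expression at the scalars $a_i,d_l$. This proves~\eqref{eq:klein}.

Since $X$ is the weighted mean of $Y_0$ and $Y$,
\begin{equation}\label{eq:gain}
(1-\rho)\tr Y_0^p+\rho\tr Y^p-\tr X^p=(1-\rho)\cB(Y_0,X)+\rho\,\cB(Y,X)\ge\rho\,\cB(Y,X).
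\end{equation}
Let $M=(X+Y)/2$. Expanding the definition shows that $\cB(Y,X)=2\cB(M,X)+\cB(X,M)+\cB(Y,M)$. We also have $\Delta^2\preceq2(X^{1/2}-M^{1/2})^2+2(Y^{1/2}-M^{1/2})^2$. Hence~\eqref{eq:klein} gives
\begin{equation}\label{eq:mid}
\cB(Y,X)\ge\tfrac\theta2\tr(M^\theta\Delta^2).
\end{equation}

Let $X'=X+\gamma\Delta^2$. Since $\Delta^2\preceq2(X+Y)$, we have $X'\preceq4M$. The function $x\mapsto x^\theta$ is operator monotone for $0<\theta\le1$~\cite[Chapter V]{Bha97}, so $(X')^\theta\preceq4M^\theta$. Using $\cB(X,X')\ge0$ and then~\eqref{eq:mid},
\[
\tr(X')^p-\tr X^p\le p\gamma\tr\bigl((X')^\theta\Delta^2\bigr)\le8\gamma\tr(M^\theta\Delta^2)\le\rho\,\cB(Y,X).
\]
Comparing with~\eqref{eq:gain} finishes the proof.
\end{proof}

\subsection{Factorization of the Smoothed Matrix}

\begin{lemma}\label{lem:tensor}
Let $\rho\in(0,1]^V$ and $\gamma=\theta\rho/16$. Let $R$ contain each $v$ independently with probability $\rho_v$. For every function $P$ from subsets of $V$ to PSD matrices of order $r$, there are matrices $F_A$, $A\subseteq V$, each with $r$ rows, such that:
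\begin{enumerate}
\item $\E P(R\cup T)=\sum_{A,B\subseteq T}F_AF_B^{\top}$ for every $T\subseteq V$;
\item the block matrix $H$ with blocks $H_{A,B}=\sqrt{\gamma^A\gamma^B}\,F_AF_B^\top$ satisfies $\tr H^p\le\E\tr P(R)^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $V$ with $[m]$. For a matrix $H$ with $r\times r$ blocks indexed by subsets of $[i]$, and for $T\subseteq[i]$, define the linear map
\[
\Sigma_T(H)=\sum_{A,B\subseteq T}(\gamma^A\gamma^B)^{-1/2}H_{A,B}.
\]
We construct, for $i=0,\dots,m$, PSD matrices $H_i(R')$ of this shape, one for each $R'\subseteq[m]\setminus[i]$, such that
\begin{gather*}
\Sigma_T(H_i(R'))=\E P\bigl((R\cap[i])\cup T\cup R'\bigr)\quad\text{for all }T\subseteq[i],\\
\E\tr H_i(R\setminus[i])^p\le\E\tr P(R)^p.
\end{gather*}
Start with $H_0=P$. Given $H_i$, let $v=i+1$ and fix $R'\subseteq[m]\setminus[v]$. Let $X$ and $\Delta$ be as in Lemma~\ref{lem:onestep} for $Y_0=H_i(R')$, $Y=H_i(R'\cup\{v\})$ and the probability $\rho_v$. Set
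\[
H_{i+1}(R')=\begin{pmatrix}X^{1/2}\\ \sqrt{\gamma_v}\,\Delta\end{pmatrix}\begin{pmatrix}X^{1/2}\\ \sqrt{\gamma_v}\,\Delta\end{pmatrix}^{\!\top},
\]
where the lower half corresponds to the index sets that contain $v$. For $T\subseteq[i]$ we have
\[
\Sigma_T(H_{i+1}(R'))=\Sigma_T(X),\qquad \Sigma_{T\cup\{v\}}(H_{i+1}(R'))=\Sigma_T\bigl((X^{1/2}+\Delta)^2\bigr)=\Sigma_T(Y).
\]
By linearity of $\Sigma_T$, this is the first property for $i+1$. The matrix $H_{i+1}(R')$ has the same nonzero eigenvalues as $X+\gamma_v\Delta^2$, so Lemma~\ref{lem:onestep} gives the second.

Finally let $H=H_m(\emptyset)$. It is PSD, so it can be written in the stated form for some matrices $F_A$.
\end{proof}

\subsection{The Truncated Likelihood Ratio: Proof of Lemma~\ref{lem:size}}

Vertices with $\rho_v=0$ never occur in $R$ or in $S$, so we discard them from the index sets below. Write $q(A)=\Pr[A\subseteq S]$. The hypothesis on $S$ reads
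\begin{equation}\label{eq:spread}
q(A)\le\Xi\,\lambda^{-|A|}\rho^A\qquad\text{for }|A|\le j .
\end{equation}
The functions $\phi_T(R)=\prod_{v\in T}\bigl(\one[v\in R]/\rho_v-1\bigr)$ are orthogonal, and $\E\phi_T^2\le1/\rho^T$. For a fixed $S$, the likelihood ratio of $R\cup S$ against $R$ is $\sum_{T\subseteq S}\phi_T$. Let $f(R)=\max\{\val(R),k-1\}$. With $R$ and $S$ independent, define
\[
\Lambda=\E_{R,S}\Bigl[\bigl(f(R)-|R\cap S|\bigr)\sum_{T\subseteq S,\ |T|\le j}\phi_T(R)\Bigr].
\]
We bound $\Lambda$ from above and from below.

\paragraph{$\Lambda$ is negative.}
For $v\in S$, the expectation of $\one[v\in R]\,\phi_T(R)$ vanishes unless $T\subseteq\{v\}$, and those two terms sum to $1$. So the term $|R\cap S|$ contributes exactly $-k$ to $\Lambda$. Hence $\Lambda=\E[f\Phi]-k$, where $\Phi=\sum_{|T|\le j}q(T)\phi_T$. We have $\E\Phi=1$. By~\eqref{eq:spread} and $\lambda\ge k$,
\[
\E\Phi^2\le\sum_{|T|\le j}\frac{q(T)^2}{\rho^T}\le\Xi\sum_Tq(T)\lambda^{-|T|}=\Xi\,(1+1/\lambda)^k\le3\,\Xi .
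\]
The function $f-(k-1)$ lies in $[0,n^2]$, and it vanishes unless $\val(R)>k-1$. By Cauchy--Schwarz,
\begin{equation}\label{eq:negative}
\Lambda\le-1+n^2\sqrt{3\,\Xi\,\Pr[\val(R)>k-1]}\le-\tfrac12 .
\end{equation}

\paragraph{$\Lambda$ is almost nonnegative.}
Take $P$ and $Q$ from Fact~\ref{fact:factor}, and apply Lemma~\ref{lem:tensor} to $P$ with $\theta=1/\log(2n)$. For every set $T'$,
\[
\sum_{T\subseteq T'}\E[P(R)\phi_T(R)]=\E P(R\cup T')=\sum_{T\subseteq T'}\ \sum_{A\cup B=T}F_AF_B^\top .
\]
By M\"obius inversion, $\E[P(R)\phi_T(R)]=\sum_{A\cup B=T}F_AF_B^\top$ for every $T$. Therefore
\[
\Lambda=\E_S\sum_{\substack{A,B\subseteq S\\ |A\cup B|\le j}}\tr\bigl(F_AF_B^\top Q(S)\bigr).
\]
All pairs with $|A|,|B|\le j/2$ appear in this sum. Together they contribute $\tr(FF^\top Q(S))\ge0$, where $F$ is the sum of $F_A$ over $A\subseteq S$ with $|A|\le j/2$.

In each remaining pair, both sets have size at most $j$ and one has size greater than $j/2$. Write $m_A=\tr(F_AF_A^\top)$. Since $Q(S)$ has operator norm at most $s+1$, such a pair contributes at most $(s+1)\sqrt{m_Am_B}$ in absolute value. The set $S$ has at most $(2k)^j$ subsets of size at most $j$. Applying Cauchy--Schwarz to the sums and then to the expectation,
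\begin{equation}\label{eq:band}
-\Lambda\le2(s+1)(2k)^j\Bigl(\sum_{|A|\le j}q(A)m_A\Bigr)^{1/2}\Bigl(\sum_{j/2<|B|\le j}q(B)m_B\Bigr)^{1/2}.
\end{equation}

Let $\tau=16\log(2n)/\lambda\le1$. Since $\tr H_{A,A}=\gamma^Am_A$, inequality~\eqref{eq:spread} gives
\[
q(A)m_A\le\Xi\,\tau^{|A|}\tr H_{A,A}\qquad\text{for }|A|\le j.
\]
Let $\Pi$ be the projection onto the blocks with $|A|\le j$. Its rank is at most $(s+1)(2n)^j$. Also $\tr P(R)^p\le(\tr P(R))^p\le n^{2p}$. By H\"older's inequality for Schatten norms and Lemma~\ref{lem:tensor},
\[
\sum_{|A|\le j}\tr H_{A,A}=\tr(\Pi H)\le\bigl((s+1)(2n)^j\bigr)^{\theta/p}\,(\tr H^p)^{1/p}\le(s+1)\,2^j\,n^2,
\]
where we used $(2n)^\theta=2$. Substituting into~\eqref{eq:band},
\[
-\Lambda\le2(s+1)^2n^2\,\Xi\,(4k)^j\,\tau^{j/4}.
\]
Together with~\eqref{eq:negative}, this proves Lemma~\ref{lem:size}. \qed

\appendix
\section{Omitted Proofs}

\subsection{Stable Sets in Locally Dense Graphs}\label{app:kw}

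\begin{proof}[Proof of Lemma~\ref{lem:kw}]
Let $r=\lfloor k/2\rfloor$. Given a stable set $S$ of size $k$, start with $T=\emptyset$ and $X=V$. While $\pi(X)>e^{-ar}$, choose the vertex $v\in X$ that maximizes $\pi(N[v]\cap X)$, breaking ties by a fixed order. If $v\in S$, add $v$ to $T$ and remove $N[v]$ from $X$. Otherwise remove only $v$ from $X$.

By hypothesis, the chosen vertex has $\pi(N[v]\cap X)\ge a\,\pi(X)$. So each addition to $T$ multiplies $\pi(X)$ by at most $1-a$. The process therefore stops with $|T|\le r$, $S\setminus T\subseteq X$ and $\pi(X)\le e^{-ar}$. Running it with $T$ in place of $S$ makes the same choices, so the final $X$ is determined by $T$. Summing first over $S\setminus T$ and then over $T$,
\[
Z_k(\pi)=k!\sum_S\pi^S\le k!\sum_{i=0}^r\frac1{i!}\cdot\frac{e^{-ar(k-i)}}{(k-i)!}\le2^ke^{-ar(k-r)} .
\]
Finally, $r(k-r)\ge k^2/5$ for $k\ge2$.
\end{proof}

\subsection{Factorization and Rescaling}\label{app:fact}

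\begin{proof}[Proof of Fact~\ref{fact:factor}]
Write $\cK$ as the image under an affine map $x(\cdot)$ of the PSD matrices in an affine subspace. After passing to the smallest face of the PSD cone that contains this slice, we may assume that the slice contains a positive definite matrix. The affine function $Y\mapsto f(R)-\sum_{v\in R}x(Y)_v$ is nonnegative on the slice. By strong duality, it agrees there with $\tr(P'Y)+c$ for some $P'\succeq0$ and $c\ge0$. For each stable set $S$, choose $Y_S$ in the slice that maps to the indicator vector of $S$. Then $P(R)=P'\oplus c$ and $Q(S)=Y_S\oplus1$ factor the slacks.

Compress all the matrices to the span of the ranges of the $Q(S)$. Let $\bar Q$ maximize the determinant over the convex hull of the $Q(S)$; it is positive definite. Replace $Q(S)$ by $\bar Q^{-1/2}Q(S)\bar Q^{-1/2}$ and $P(R)$ by $\bar Q^{1/2}P(R)\bar Q^{1/2}$, so that the maximizer becomes the identity. The derivative of the determinant at the identity in the direction $Q(S)-I$ is then nonpositive, which gives $\tr Q(S)\le s+1$. Moreover $\tr P(R)$ is now a convex combination of the slacks $f(R)-|R\cap S|$, so it is at most $n^2$.
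\end{proof}

\subsection{Lexicographic Powers}

The construction is Abbott's product~\cite{Abb72}. The formulation comes from Chv\'atal's description of the stable set polytope under substitution~\cite{Chv75}; see also~\cite{HL19}.

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
Let $\mu=\lfloor\sqrt{\log s}/4\rfloor$, $m=2^\mu$ and $r=\lceil(\log n)/\mu\rceil$. By~\cite{Erd47} there is a graph $H$ on $[m]$ with $\hom(H)\le2\mu$. Define $G'$ on the words $[m]^r$ by joining two words when their letters at the first position where they differ are adjacent in $H$.

A set of words is stable exactly when, for every prefix $w$, the letters that follow $w$ in these words form a stable set of $H$. The same is true for cliques. Hence $\hom(G')\le(2\mu)^r$.

For every word $w$ of length less than $r$ and every stable set $S$ of $H$, including the empty set, take a variable $y_{w,S}\ge0$. Define $z_\emptyset=1$ and $z_{wi}=\sum_{S\ni i}y_{w,S}$, impose the equations $\sum_Sy_{w,S}=z_w$, and project to $(z_w)_{w\in[m]^r}$. Every stable set of $G'$ arises from a $0/1$ solution.

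Conversely, given a solution, mark the empty word. At each marked word $w$ of length less than $r$, choose $S$ with probability $y_{w,S}/z_w$, and mark the words $wi$ with $i\in S$. Each word $w$ is then marked with probability $z_w$, and the marked words of length $r$ form a stable set. So the projection is exactly $\STAB(G')$.

The graph $H$ has at most $(m+1)^{2\mu}\le2^{4\mu^2}\le s^{1/4}$ stable sets. There are at most $m^r\le mn\le s^{3/4}$ words of length less than $r$. So there are at most $s$ variables. Let $G$ be any induced subgraph of $G'$ on $n$ vertices. Setting the other coordinates to zero gives a formulation of $\STAB(G)$ of the same size. Since $\sqrt{\log s}\le\log n$,
\[
\log\hom(G)\le r\log(2\mu)=O\Bigl(\frac{\log n}{\sqrt{\log s}}\log\log n\Bigr).\qedhere
\]
\end{proof}

\end{document}
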